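\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\DeclareMathOperator{\dist}{dist}

\title[Disordered self-avoiding walk in dimension four]{Quenched and annealed connective constants differ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nearest-neighbor self-avoiding walk on $\Z^4$ in an i.i.d.\ random environment. Four is the dimension in which the Harris criterion gives no answer. We prove that the quenched connective constant is strictly smaller than the annealed one, however weak the disorder is. In particular this holds on the infinite percolation cluster for every $p<1$.
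\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
The self-avoiding walk on a disordered lattice describes a long polymer chain in a medium with impurities. It was introduced by Chakrabarti and Kert\'esz \cite{CK}, and its mathematical study was started by Lacoin \cite{L14a,L14b} and continued by Chino and Sakai \cite{CS}.

Let $\cS_N$ be the set of $N$-step nearest-neighbor self-avoiding paths in $\Z^d$ that start at $0$, and let $c_N$ be its cardinality. By submultiplicativity, the connective constant $\mu:=\lim c_N^{1/N}$ exists and $c_N\ge\mu^N$. The environment is a family $(\go_e)$ of i.i.d.\ nonnegative variables indexed by the edges, with law $\bbP$. We assume only that
\begin{equation}\label{env}
\bbE\,\go_e=1,\qquad \bbP(\go_e=1)<1 .
\end{equation}
The partition function and its normalized version are
\[
Z_N:=\sum_{S\in\cS_N}\prod_{e\in S}\go_e,\qquad W_N:=Z_N/c_N .
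\]
For bond percolation with parameter $p$ one takes $\go_e=p^{-1}\ind_{\{e\text{ is open}\}}$. Then $p^NZ_N$ counts the open self-avoiding paths. On the event that $0$ is in the infinite cluster, $\mu_d(p):=p\limsup Z_N^{1/N}$ is a.s.\ constant \cite{L14a}. It is called the \emph{quenched connective constant}, and $p\mu$ is the \emph{annealed} one.

\subsection{Weak and strong disorder}
Since $\bbE W_N=1$, we always have $\limsup Z_N^{1/N}\le\mu$. The question is whether an arbitrarily weak disorder makes this inequality strict. The Harris criterion says that it should if $d\nu<2$, where $\nu$ is the displacement exponent of the walk without disorder. Le Doussal and Machta \cite{LDM} predicted that disorder is always relevant for $d=2,3$, and that there is a weak disorder phase for $d>4$. On the rigorous side, the following is known.

\begin{theorem}[\cite{L14a,L14b}]
If $d=2$, then $\mu_d(p)<p\mu$ for every $p\in(p_c,1)$. If $d$ is large, the same holds for $p>p_c$ close enough to $p_c$.
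\end{theorem}

For $d=4$ one expects $\nu=1/2$, so that $d\nu=2$. This case was left open even as a conjecture: \cite{L14a} refrains from a prediction, while \cite{L14b} lists it among the dimensions where a weak disorder phase is expected.

The marginal case for directed polymers is dimension $1+2$. It was solved in \cite{L10} by fractional moments, coarse graining, and a change of measure built on a quadratic form of the environment. That proof relies on precise estimates for the simple random walk. Nothing comparable is available for the self-avoiding walk on $\Z^4$. The lace expansion needs $d\ge5$ \cite{HS}, and the renormalization group of \cite{BBS} needs a weak repulsion. Upper bounds on the displacement are those of sub-ballistic type \cite{DH,APPP}.

\subsection{Presentation of the results}
From now on $d=4$.

\begin{theorem}\label{main}
For every environment satisfying \eqref{env} there is $c>0$ such that
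$\bbE\sqrt{W_N}\le e^{-cN}$ for all large $N$. Hence, almost surely,
\[
\limsup_{N\to\infty}Z_N^{1/N}<\mu .
\]
In particular $\mu_4(p)<p\mu$ for every $p\in(p_c,1)$.
\end{theorem}

The second assertion follows from the first by Markov's inequality and the Borel--Cantelli lemma. To prove the first, we suppose that
\begin{equation}\label{H}
\limsup_{N\to\infty}\frac1N\log\bbE\sqrt{W_N}=0,
\end{equation}
and we extract from this assumption the missing information about the walk without disorder. Give a self-avoiding path $\eta$ with $|\eta|$ steps the \emph{weight} $w(\eta):=\mu^{-|\eta|}$. Let $G(x)$ be the total weight of such paths from $0$ to $x$, and let
\[
B:=\sum_{x\in\Z^4}G(x)^2
\]
be the critical bubble diagram. Theorem \ref{main} follows at once from the next two statements.

\begin{proposition}\label{finite}
If \eqref{H} holds, then $B<\infty$.
\end{proposition}

\begin{proposition}\label{infinite}
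On $\Z^4$ we have $B=\infty$.
\end{proposition}

\begin{rem}\rm
The proof is by contradiction and gives no lower bound on $c$.
\end{rem}

\begin{rem}\rm
Proposition \ref{infinite} is the expected behavior at the upper critical dimension. Compare \cite{BBS} for the weakly self-avoiding walk and \cite{DP} for the Ising model. We know of no published proof for the strictly self-avoiding walk, so we give one.
\end{rem}

\subsection{Organization of the paper}
The proof has four steps.
\begin{itemize}
\item[(a)] In Section \ref{sec:frac} we adapt the method of \cite{L10}. Under \eqref{H}, there are many walks along which multilinear forms of the environment are rarely large.
\item[(b)] In Section \ref{sec:surg} we show that two arbitrary self-avoiding paths can be glued into one, at a cost linear in the number of their near-contacts.
\item[(c)] In Section \ref{sec:finite} we fill a large box with walks at a small density $\varrho$. By (b) this costs $O(\varrho^2)$ per site. The quadratic form detects such a box at a rate $\varrho^2$ times the overlap of two independent walks. By (a) the overlap must be finite, and we deduce Proposition \ref{finite}.
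\item[(d)] In Section \ref{sec:infinite} we show that $B<\infty$ forces a diffusive upper bound on the displacement. In dimension four this gives $B=\infty$.
\end{itemize}

The method of step (a) originates in work on pinning models \cite{DGLT,T,GLT}. Multilinear forms were used in \cite{GLT2,BL}, and a coarse graining for undirected paths in \cite{L14a}. Step (c) uses a quantitative form of Kesten's pattern argument \cite{K}, in the spirit of the rare-stretch strategy of \cite{GT}. Other borrowed ideas are credited where they appear.

\smallskip\noindent\emph{Conventions.} A \emph{walk} is a nearest-neighbor self-avoiding path, often identified with its set of vertices. The weight of a family of walks is the sum of their weights. Distances and $|x|$ refer to the $\ell^1$ norm, $\Lambda_R:=[-R,R]^4$, and $\#$ denotes cardinality. The constants $c,C$ may change from line to line. They depend only on the law of $\go$, unless a subscript indicates otherwise.

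\section{Fractional moment and change of measure}\label{sec:frac}

\subsection{A field of signs}
For a walk $S$, let $\bbP_S$ be the law with density $\prod_{e\in S}\go_e$ with respect to $\bbP$. Let $\psi(\go_e)$ be the multiple of $\ind_{\{\go_e>1\}}-\bbP(\go_e>1)$ for which $\bbE[\go_e\psi(\go_e)]=1$. Let $\nu_a$ be the law of two independent signs of mean $a$. We fix $\beta\in(0,1)$ so small that
$\nu_0+\psi(\go_e)(\nu_{4\beta}-\nu_0)$
is always a probability. Using this law, and independently for each edge, we draw a sign for each of its two half-edges. Each vertex $x$ then copies the sign of one of its eight half-edges, chosen uniformly. We call the result $\sigma_x$.

Under $\bbP$ the $\sigma_x$ are i.i.d.\ uniform signs. Under $\bbP_S$ they are independent, with mean $\beta$ at the inner vertices of $S$, $\beta/2$ at its endpoints, and $0$ elsewhere.

\subsection{Coarse graining}
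Let $\cA_1,\cA_2$ be events depending on $(\sigma_x)_{x\in\Lambda_r}$, with $\bbP(\cA_i)\le\gep_i$ for some $\gep_i\in(0,1]$. A vertex $x$ of a walk $S$ is \emph{$i$-marked} if $\bbP_S(\sigma_{x+\cdot}\in\cA_i)\ge1/2$.

\begin{lemma}\label{coarse}
Assume \eqref{H}. Along some sequence $N\to\infty$, at least $\mu^{N-o(N)}$ walks of $\cS_N$ have at most $Cr^4\gep_i^{1/4}N$ vertices that are $i$-marked, for both $i=1$ and $i=2$.
\end{lemma}

\begin{proof}
Set $L_i:=\lfloor\gep_i^{-1/4}\rfloor$, $J:=(2r+1)^4$ and $\vartheta_i:=300J/L_i$. Let $\cE$ be the event that, for $i=1,2$, every walk of $\cS_N$ has at most $\vartheta_iN$ vertices $x$ with $\sigma_{x+\cdot}\in\cA_i$.

Fix $i$ and take $N\ge L_i$. Tile $\Z^4$ with cubes of side $L_i$, and record the cube occupied by the walk every $L_i$ steps. There are at most $81^{N/L_i}$ possible records. Each of them confines the walk to a corridor of at most $162L_i^3N$ vertices. Let $Y$ count the vertices $x$ of a given corridor with $\sigma_{x+\cdot}\in\cA_i$. These events are independent within each residue class modulo $2r+1$. H\"older's inequality over the $J$ classes therefore gives $\bbE e^{Y/J}\le e^{280N/L_i}$. By a union bound, $\bbP(\cE^c)\le2e^{-N/L}$, where $L:=\max(L_1,L_2)$.

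We change the measure by the factor $g:=\ind_{\cE}+e^{-N/L}\ind_{\cE^c}$. The Cauchy--Schwarz inequality gives
\[
\big(\bbE\sqrt{W_N}\big)^2\le\bbE[g^{-1}]\,\bbE[gW_N]\le 3e^{-N/L}+\frac3{c_N}\sum_{S\in\cS_N}\bbP_S(\cE).
\]
Suppose that $S$ has more than $4\vartheta_iN$ vertices that are $i$-marked. Then the number of $x\in S$ with $\sigma_{x+\cdot}\in\cA_i$ has $\bbP_S$-mean at least $2\vartheta_iN$. It depends on at most $J(N+1)$ independent signs, and each sign changes it by at most $J$. By the bounded differences inequality, $\bbP_S(\cE)$ is exponentially small, uniformly in such $S$. By \eqref{H}, the other walks must form a fraction $e^{-o(N)}$ of $\cS_N$ along a subsequence.
\end{proof}

\subsection{Multilinear forms}
A \emph{test function} is a translation invariant function $f\ge0$ on the nonempty finite subsets of $\Z^4$ that vanishes on sets of large diameter. We put
\[
S_f(\Gamma):=\sum_{A\subset\Gamma}f(A),\qquad \|f\|^2:={\sum_A}^*\beta^{-2\#A}f(A)^2,
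\]
where the starred sum runs over the sets whose lexicographically first point is $0$. Adding or removing one vertex changes $S_f$ by at most $C_f$. For $\|f\|=1$, consider
\[
F:=\sum_{A\subset\Lambda_r}\beta^{-\#A}f(A)\prod_{x\in A}\sigma_x .
\]
When $f$ is supported on pairs, this is a quadratic form of the type used in \cite{L10}.

Group the terms of $F$ according to the cube of a fixed large tiling that contains the first point of $A$. The resulting sums are centered and bounded by $C_f$, and their variances add up to at most $\#\Lambda_r$. They fall into $16$ families of independent variables. H\"older's inequality gives $\log\bbE e^{\theta F}\le16\theta^2\#\Lambda_r$ for $0\le\theta\le\theta_f$. Hence
\begin{equation}\label{null}
\bbP(F\ge ar^4)\le e^{-ca^2r^4}\qquad\text{for }0<a\le a_f,
\end{equation}
with $c$ independent of $f$. On the other hand, if $\eta\subset\Lambda_r$ consists of inner vertices of $S$, then
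\begin{equation}\label{planted}
\bbE_SF\ge S_f(\eta),\qquad \mathrm{Var}_S(F)\le C_fr^4 .
\end{equation}

\section{Surgery on self-avoiding paths}\label{sec:surg}

The goal of this section is the following statement. It makes no assumption on the two walks, which may fill whole regions or have trapped endpoints.

\begin{proposition}\label{glue}
There are constants $K_0\le K$ with the following property. Let $\eta,\eta'$ be walks of positive length, and suppose that $\eta$ ends within distance $K_0$ of the first vertex $o$ of $\eta'$. Let $\cI$ be the set of vertices of $\eta'$ within distance $K_0$ of $\eta$, and $I:=\#\cI$. One can define a walk $\zeta=\eta\star\eta'$, in a way that commutes with translations, such that:
\begin{itemize}
\item[(i)] At distance more than $K$ from $\cI$, $\zeta$ has the same vertices, edges and endpoints as $\eta\cup\eta'$. It starts within $K_0$ of the start of $\eta$ and ends within $K_0$ of the end of $\eta'$.
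\item[(ii)] It passes within $K$ of $o$, and within $KI$ of every vertex of $\eta\cup\eta'$.
\item[(iii)] For every $\zeta$ we have $\sum w(\eta)w(\eta')e^{-KI}\le w(\zeta)$, where the sum runs over the pairs with $\eta\star\eta'=\zeta$ and a prescribed value of $|\eta'|$. The same holds if $o$ is prescribed instead of $|\eta'|$.
\end{itemize}
\end{proposition}

A \emph{system} is a finite family of disjoint paths. Two ends are \emph{mates} if they belong to the same path. If we join two ends that are not mates through unused vertices, we obtain again a system. Among any three ends, two are not mates.

\subsection{Three lemmas}
The first lemma is a variant of a path-factor theorem of Egawa and Furuya \cite{EF}.

\begin{lemma}\label{cover}
Consider a finite bipartite graph with parts $T$ and $U$, and nonnegative flows on its edges. Suppose that the flows add up to $1$ at each vertex of $T$, and to less than $4/3$ at each vertex of $U$. Then $T$ can be covered by disjoint paths, each of which is a single edge or a five-vertex path with both ends in $T$.
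\end{lemma}

\begin{proof}
By shifting flow around cycles and discarding the edges without flow, we may assume that the graph is a forest. Root each tree in $U$. Call $x\in T$ \emph{needy} if it is a leaf, or if it has exactly one child and that child has a leaf among its children. A needy vertex sends more than $2/3$ to its parent. Hence a vertex of $U$ has at most one needy child. Match every needy vertex with its parent.

Now let $x\in T$ not be needy. If a child of $x$ has no needy child, match $x$ with it. Otherwise, suppose that a child $v$ of $x$ has a needy child $y$ that is not a leaf. Then $y$ has a child $v'$ with a leaf $y'$, and we use the path $x\,v\,y\,v'\,y'$. In the remaining case $x$ has two children $v,v'$ with leaves $y,y'$, and we use $y\,v\,x\,v'\,y'$. These paths absorb some of the matched edges, and the resulting paths are disjoint.
\end{proof}

\begin{lemma}\label{funnel}
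Let $r\ge160$ be a multiple of $4$. Let $T$ be a set of ends of a system, all on the sphere $|x|=r$. Suppose that the vertices $y$ with $r/4\le|y|<r$ that can be reached from $T$ by steps towards $0$ are unused. Then the ends in $T$ can be extended by steps towards $0$, some of them being joined in pairs, so that we still have a system and each remaining end $x$ satisfies
\[
|x|=r/4+40,\qquad m(x):=|x|-|x|_\infty\le40 .
\]
\end{lemma}

\begin{proof}
Suppose that the ends satisfy $|x|=n$ and $m(x)\le W$, where $n=r/4+W$ and $W>40$. This is true initially with $W=3r/4$. We show how to lower $W$ by one.

Let $i(x)$ be the first index at which $|x_i|$ is maximal. Along the step that decreases $|x_j|$, let $x$ send the flow
\[
\frac{|x_j|}{W}\ind_{\{j\ne i(x)\}}+\Big(1-\frac{m(x)}W\Big)\frac{|x_j|}n .
\]
These flows add up to $1$. A step towards $0$ never increases $m$, and it decreases $m$ if $j\ne i(x)$. So the flow only reaches vertices $v$ with $m(v)\le W-1$.

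Such a $v$ has at most $8$ neighbors $x$ with $|x|=n$. For each of them $m(x)\ge m(v)$, and $j\ne i(x)$ implies $j\ne i(v)$. The flow received by $v$ is thus at most
\[
\frac{m(v)+6}W+\Big(1-\frac{m(v)}W\Big)\frac{n+7}n\le1+\frac{13}W<\frac43 .
\]
Apply Lemma \ref{cover}, and move the ends along the single edges. Treat the paths $x_0v_1x_1v_2x_2$ one after the other. One of $x_0,x_2$, say $x_0$, is not the current mate of $x_1$. Join $x_0$ to $x_1$ through $v_1$, and move $x_2$ to $v_2$.
\end{proof}

Each remaining end is within distance $40$ of a coordinate axis. If $100\le\rho\le r/20$, these ends can go on towards $0$ along distinct straight lines, which we call \emph{lanes}, until they hit the cube $\Lambda_\rho$. We call this cube a \emph{room}.

\begin{lemma}\label{room}
There is $\rho_0\ge100$ such that the following holds for $\rho\ge\rho_0$. Take any pairing of a set of vertices on the surface of $\Lambda_\rho$, all within distance $80$ of the centers of the faces. Then the pairs can be joined in $\Lambda_\rho$ by disjoint paths of length $O(\rho)$. At the price of adding its length, one of these paths can be made to run through any given walk in $\Lambda_{\rho/2}$ whose endpoints lie on the surface of $\Lambda_{\rho/2}$.
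\end{lemma}

\begin{proof}
The number of these vertices is bounded. Number them so that, on each face, a chosen tangential coordinate is nonincreasing. For each pair, reserve a short column perpendicular to one face. Place these columns far from each other, and from the center and the rim of the face.

The $i$-th vertex goes straight inwards to the surface of $\Lambda_{\rho-i}$. On that surface it moves in the positive chosen direction, which takes it clear of the later vertices. It then travels on the same surface to the column of its pair, avoiding the other columns and the middles of the faces.

For the last assertion, give two columns to one pair. Connect them to the given walk through the unused part of the room.
\end{proof}

\subsection{Proof of Proposition \ref{glue}}
Fix $\rho=\rho_0$ and an even integer $\Delta\ge20\rho$. Set $r:=100\Delta$ and $K_0:=2r$, and place the origin at $o$.

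Let $U$ be the union of the closed cubes of the grid $10r\Z^4$ that lie within distance $10r$ of $\cI$. It consists of at most $CI$ cubes. Its components are at distance at least $10r$ from each other, and both walks visit each component. Put $Z:=U\cap\Delta\Z^4$ and $\delta(x):=\dist(x,Z)$.

The \emph{frame} $\mathbb F$ consists of the rooms $z+\Lambda_\rho$, $z\in\Delta\Z^4$, and of the vertices within distance $40$ of the coordinate lines through these points $z$. In each room we reserve two \emph{ports}, which are surface vertices at distance $60$ from the center of a face. Primes denote the same objects shifted by $\frac\Delta2(1,1,1,1)$. The frames $\mathbb F$ and $\mathbb F'$ are disjoint, and $\delta,\delta'\le4\Delta$ on $U$.

\smallskip\noindent\emph{Step 1: moving $\eta$ into the frame.}
We treat the components of $U$ one after the other. Near the current component, delete the edges of $\eta$ that have an endpoint with $\delta<r$. Join the two endpoints of $\eta$ by an imaginary edge. If an endpoint has $\delta\le r$, attach the imaginary edge to a port of the nearest room instead. We obtain a system whose ends are ports or vertices with $\delta=r$.

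Assign each vertex to the nearest point $z\in Z$, breaking ties by a fixed order. The resulting cell of $z$ is stable under steps towards $z$. We can therefore apply Lemma \ref{funnel} in each cell in turn, and bring the remaining ends along lanes to the room of $z$. If a lane in direction $e$ is used at $z$, then $z+\Delta e\notin Z$, because the lane lies in the cell of $z$. So between any two neighboring rooms of $Z$ we have two free parallel lines in $\mathbb F$.

Take a spanning tree of the points of $Z$ in the component, rooted at the lexicographically first one. Go through it from the leaves to the root. In each room, pair off ends that are not mates until at most two are left, and send those to the parent room. Lemma \ref{room} realizes these connections. At the root exactly two ends are left. They are mates, and we join them. The result is a single cycle, from which we remove the imaginary edge.

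When all the components have been treated, we have a walk $\tilde\eta$ with these properties:
\begin{itemize}
\item it has the same edges as $\eta$ outside $\{\delta\le r\}$, and it visits each root room;
\item its vertices with $\delta<r/4$ belong to $\mathbb F$;
\item each of its vertices is within distance $r$ of $\eta$, or has $\delta\le\Delta$.
\end{itemize}

\smallskip\noindent\emph{Step 2: joining.}
Construct $\tilde\eta'$ from $\eta'$ in the same way, using $Z'$ and $\mathbb F'$. Suppose that $x$ belongs to both $\tilde\eta$ and $\tilde\eta'$. If $x$ is within distance $r$ of both $\eta$ and $\eta'$, then $x\in U$. Otherwise $\delta(x)\le\Delta$ or $\delta'(x)\le\Delta$. In all cases $\delta(x),\delta'(x)\le4\Delta<r/4$, so $x\in\mathbb F\cap\mathbb F'$. This is impossible, so the two walks are disjoint.

The end of $\tilde\eta$ and the start of $\tilde\eta'$ are ports within distance $3r$ of $o$. Join them by a path that stays within distance $5r$ of $o$ and otherwise avoids both frames. This path lies in $U$, so it avoids both walks. We have defined $\zeta$, and (i) and (ii) hold for $K$ large.

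\smallskip\noindent\emph{Step 3: counting.}
Fix $\zeta$ and the value of $I$. There are boundedly many positions for the grids. Given $|\eta'|$ or $o$, there are at most $(CI)^2$ ways to split $\zeta$ into $\tilde\eta$, the joining path and $\tilde\eta'$.

At most $CI$ vertices of $\tilde\eta'$ are within distance $3\Delta$ of $\tilde\eta$. Because of the root rooms, every component of $U$ is within distance $3\Delta$ of one of these vertices. Counting connected sets of cubes, we find at most $C^I$ possibilities for $U$. Given $U$, there are at most $C^I$ possibilities for the edges and endpoints of $\eta$ and $\eta'$ near $U$.

Thus $\zeta$ has at most $C^I$ preimages with this value of $I$. For each of them, $|\eta|+|\eta'|$ differs from $|\zeta|$ by at most $CI$. Summing over $I\ge1$ gives (iii) for $K$ large. \qed

\subsection{Gluing many walks}
Let $\eta_1,\dots,\eta_k$ be placed end to end, and let $\zeta:=(\cdots(\eta_1\star\eta_2)\cdots)\star\eta_k$. Each gluing creates new vertices only within distance $K$ of the piece being added. Hence the sum of the successive values of $I$ is at most
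\[
\bar I:=\sum_{i=2}^k\#\{x\in\eta_i:\ \dist(x,\eta_1\cup\dots\cup\eta_{i-1})\le2K\}.
\]
If, for each $i\ge2$, the length or the first vertex of $\eta_i$ is prescribed, then (iii) gives
\begin{equation}\label{kraft}
\sum_{(\eta_1,\dots,\eta_k)\mapsto\zeta}e^{-K\bar I}\prod_iw(\eta_i)\le w(\zeta).
\end{equation}
For a random walk $\eta$, write $\cH(\eta):=H(\eta)-\bbE|\eta|\log\mu$. Here $H$ is the Shannon entropy, and walks are taken up to translation. Suppose that the pieces are independent, and let $D$ record the prescribed data. Then \eqref{kraft} and Gibbs' inequality give
\begin{equation}\label{entropy}
\sum_i\cH(\eta_i)\le\cH(\zeta)+H(D\mid\zeta)+K\,\bbE\bar I .
\end{equation}

\section{Proof of Proposition \ref{finite}}\label{sec:finite}

Throughout this section we assume \eqref{H}.

\subsection{Walks that can be detected have a small weight}

\begin{lemma}\label{rare}
Let $\|f\|=1$ and $0<\delta\le\delta_f$. Let $\Pi$ be the weight of the walks $\eta\subset\Lambda_R$ that have both endpoints on the surface of $\Lambda_R$ and satisfy $S_f(\eta)\ge\delta R^4$. Then $\Pi\le\exp(-c\delta^2R^4)$ for all large $R$, with $c$ independent of $f$ and $\delta$.
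\end{lemma}

\begin{proof}
We call these walks \emph{patterns}. Apply Lemma \ref{coarse} with $r=40R$ and
\[
\cA_1:=\Big\{\sum_{x\in\Lambda_r}\sigma_x\ge r^{5/2}\Big\},\qquad \cA_2:=\{F\ge\delta R^4/2\}.
\]
We can take $\gep_1=e^{-cr}$ and, by \eqref{null}, $\gep_2=e^{-c\delta^2R^4}$. Set $\vartheta:=Cr^4\gep_2^{1/4}$, with $C$ as in Lemma \ref{coarse}. We use Chebyshev's inequality twice. If a vertex $x$ is not $1$-marked, the walk has at most $Cr^{5/2}$ vertices in $x+\Lambda_r$. By \eqref{planted}, all the vertices of a translated pattern lying in the interior of a walk are $2$-marked.

In each walk given by Lemma \ref{coarse}, fix $cN/r^4$ vertices that are not $1$-marked, at distance at least $10r$ from each other and from the endpoints. Choose $k:=\lfloor\vartheta N\rfloor$ of them, and a pattern for each. Around each chosen vertex $x$, erase the walk in the open ball of radius $r$. Reconnect the ends as in Step 1 above, with the single room $x+\Lambda_{2R}$, and let the last connection run through the translated pattern. Besides the pattern, this adds at most $Cr^{7/2}$ steps.

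The new walk has length $O(N)$ and at most $Cr^4k$ vertices that are $2$-marked. Each chosen vertex is within distance $4R$ of one of them. To invert the construction it suffices to specify the chosen vertices, the endpoints of the patterns and the erased edges. There are at most $e^{Cr^3k}$ ways to do so. The walks of length $O(N)$ starting at $0$ have weight $e^{o(N)}$, so
\[
e^{-o(N)}\Big(\frac c{\vartheta r^4}\Big)^k\Pi^k\le e^{Cr^{7/2}k+o(N)} .
\]
Letting $N\to\infty$ gives $\Pi\le\vartheta e^{Cr^{7/2}}$, which proves the lemma.
\end{proof}

\subsection{The overlap of a stationary walk}
Let $\bQ$ be a limit point of the law of the uniform $N$-step walk, seen from a uniformly chosen time. It is a law on bi-infinite walks $\gamma$ with $\gamma_0=0$ and stationary increments, and it is invariant under the symmetries of the lattice. Subadditivity and concavity of the entropy give
\begin{equation}\label{maxent}
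H(\gamma[0,n])\ge n\log\mu\qquad\text{for all }n .
\end{equation}
Put $s(f):=\sum^*_Af(A)\bQ(A\subset\gamma)$. By stationarity, the mean of $S_f(\gamma[0,n])$ is at most $(n+1)s(f)$, and it equals $ns(f)+o(n)$.

\begin{lemma}\label{overlap}
For every test function, $s(f)\le C\|f\|$. In particular the function $\Gamma(x):=\bQ(x\in\gamma)$ belongs to $\ell^2(\Z^4)$.
\end{lemma}

\begin{proof}
The second claim follows by taking $f(\{0,x\})=\Gamma(x)$ for $0<|x|\le\ell$, and letting $\ell\to\infty$. For the first, suppose that $\|f\|=1$ and $s:=s(f)>0$. We choose $\varrho$ small, then $n$ large, then $R$ large.

The event $S_f(\gamma[0,n])\ge sn/2$ has probability bounded below as $n\to\infty$. By \eqref{maxent} and $c_n=\mu^{n+o(n)}$, it has weight $e^{-o(n)}$. So there are a point $v$ and a family $\cA$ of $n$-step walks from $0$ to $v$, all with $S_f\ge sn/2$, whose weight is at least $e^{-\varrho n}$.

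Let $\ell:=\lceil(n/\varrho)^{1/4}\rceil$, so that $\ell\le\varrho n$. In $\Lambda_{R/2}$, arrange $k$ disjoint cubes of side $\ell$, with consecutive ones adjacent and $kn\asymp\varrho R^4$. Pick independent uniform points $u_i,u_i'$ in the $i$-th cube. For $i=1,\dots,k$, we lay down
\begin{itemize}
\item a uniform element of $\cA$, translated to go from $u_i$ to $u_i+v$;
\item another one, translated and reversed to go from $u_i'+v$ to $u_i'$.
\end{itemize}
All these choices are independent. Link consecutive pieces by shortest paths. Link the first and the last piece to two opposite faces of $\Lambda_R$ by straight segments. The links have total length $O(k\ell+R)$.

For any vertex $y$, the expected number of pieces that visit $y$ is at most $Cn/\ell^4\le C\varrho$. Each piece is independent of the other pieces and of the links not adjacent to it. Therefore
\[
\bbE\bar I\le C(k\varrho n+k\ell+R)\le C\varrho^2R^4 .
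\]
Fix values of the $u_i,u_i'$ for which this bound holds conditionally. All the lengths are now deterministic, and at least half of the choices of pieces have $\bar I\le C\varrho^2R^4$.

Glue the pieces and the links. By \eqref{kraft}, the resulting walks have weight at least $\exp(-C\varrho^2R^4)$. They lie in $\Lambda_R$, their endpoints are on its surface, and by Proposition \ref{glue}(i),
\[
S_f(\zeta)\ge ksn-C_f\bar I\ge cs\varrho R^4
\]
if $\varrho$ is small enough. Lemma \ref{rare} gives $cs^2\varrho^2\le C\varrho^2$, and the constants do not depend on $f$.
\end{proof}

\subsection{Concatenation}
Let $T$ be large. A \emph{spacer} is a walk $\gamma[0,U]$, where $\gamma$ has law $\bQ$ and $U$ is independent and uniform on $\{T+1,\dots,2T\}$. By \eqref{maxent}, a spacer has $\cH\ge\log T$. The law $p$ of its displacement satisfies $p\le\Gamma/T$, so that $\|p\|_2\le C/T$.

\begin{lemma}\label{growth}
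We have $\sum_{j\ge2}\|p^{*j}\|_\infty\le C\|p\|_2^2$.
\end{lemma}

\begin{proof}
We work on the dual torus, with normalized Lebesgue measure $|\cdot|$. The function $\phi:=\hat p^{\,2}$ is the characteristic function of $p*p$. Hence $q:=\sqrt{1-\phi}$ is subadditive, and it is invariant under the lattice symmetries. Let $E_t:=\{q\le t\}$, and let $L$ be the set of points $a$ of the circle with $q(ae_1)\le2t$.

Adding $\theta\in E_t$ to a reflection of itself shows that $2\theta_i\in L$ for each $i$. Thus $|E_t|\le|L|^4$. For $t\le1/16$ and $j=\lfloor1/(16t)\rfloor$, the $j$-fold sumset $jL$ satisfies $(jL)^4\subset E_{1/2}$. Moreover $|E_{1/2}|\le\frac43\int\phi=\frac43\|p\|_2^2<1$.

For nonempty closed subsets of the circle one has $|E+E'|\ge\min(1,|E|+|E'|)$, see \cite{M}. So $|jL|\ge j|L|$, and $|E_t|\le Ct^4\|p\|_2^2$. Finally,
$\sum_{j\ge2}\|p^{*j}\|_\infty\le2\int\phi/q^2\le C\|p\|_2^2$.
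\end{proof}

A random walk $\eta$ has two occupation functions $x\mapsto P(x\in\eta)$. They are obtained by putting its first, or its last, vertex at the origin. Let $\mathsf e(\eta)\ge1$ be the larger of their $\ell^2$ norms. A spacer has $\mathsf e\le C$.

Let $\eta,\eta'$ be independent, and let the vector from the end of $\eta$ to the start of $\eta'$ be independent of both. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\bbE\,\#\{(x,y)\in\eta\times\eta':|x-y|\le\ell\}\le C_\ell\,\mathsf e(\eta)\mathsf e(\eta').
\end{equation}

\begin{lemma}\label{concat}
If a random walk $\zeta$ has $1\le|\zeta|\le CT$ and $\mathsf e(\zeta)\le C$, then $\cH(\zeta)\le\log T+C'$, where $C'$ does not depend on $T$.
\end{lemma}

\begin{proof}
Glue $k$ independent copies of $\zeta$, each followed by two independent spacers. For two pieces separated by fewer than two spacers, we use \eqref{cs}. Two pieces separated by $j\ge2$ spacers contribute at most $CT^2\|p^{*j}\|_\infty$ to $\bbE\bar I$. By Lemma \ref{growth}, $\bbE\bar I\le Ck$.

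Apply \eqref{entropy}, with $D$ the list of the lengths. Its entropy is at most $3k\log T+Ck$. Since $c_N=\mu^{N+o(N)}$, the glued walk has $\cH\le o(k)$. We obtain
$k\cH(\zeta)+2k\log T\le3k\log T+Ck+o(k)$.
\end{proof}

The next lemma transfers Lemma \ref{overlap} from $\bQ$ to arbitrary random walks.

\begin{lemma}\label{transfer}
Let $\eta$ be a random walk from $0$ to a random point $v$, with $1\le|\eta|\le n$. Let $A$ be a random subset of $\eta$. Then
\[
H(\eta,A)-\bbE|\eta|\log\mu\le\tfrac12H(A,v)+C_1\big(\bbE\#A+\mathsf e(\eta)\big),
\]
where $C_1$ depends neither on $n$ nor on the law of $(\eta,A)$.
\end{lemma}

\begin{proof}
Take $T$ large in terms of $n$. Place independent spacers $\gamma$ before $\eta$ and $\gamma'$ after it, and let $\zeta:=(\gamma\star\eta)\star\gamma'$. By \eqref{cs}, $\bbE\bar I\le C\mathsf e(\eta)$.

The walk $\zeta$ lies within distance $K$ of $\gamma\cup\eta\cup\gamma'$, and its endpoints have moved by at most $2K_0$. Hence $\mathsf e(\zeta)\le C(\|\Gamma\|_2+n\|p\|_2)\le C$. Lemma \ref{concat} gives
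\begin{equation}\label{t1}
\cH(\zeta)\le\log T+C .
\end{equation}

Let $o',v'$ be vertices of $\zeta$ nearest to $0$ and to $v$. By Proposition \ref{glue}(ii), $|v'-v|\le K$ and $|o'|\le\min(K+K\bar I,\,n+K)$. Consider the set
\[
Y:=(A\cap\zeta)\cup\{o',v'\},
\]
and let $\pi$ be the law of its translation class. The set $Y$ is determined by $(A,v)$, a subset of $A$, and the vectors $o'$ and $v'-v$. So the entropy of $\pi$ satisfies
\begin{equation}\label{t2}
H(\pi)\le H(A,v)+\bbE\#A+C\mathsf e(\eta).
\end{equation}

Define the test function $f(Y):=\beta^{\#Y}\pi(Y)^{1/2}$. It has $\|f\|=1$, it is at most $1$, and it vanishes on sets of diameter larger than $Cn$. Any set that contributes to $S_f(\zeta)$ either lies in one spacer, or meets both spacers, or contains a vertex of neither. By Lemma \ref{overlap} and \eqref{cs},
\[
\bbE S_f(\zeta)\le CT+C_n\le 2CT .
\]
Given $\zeta$, the numbers $f(Y)/S_f(\zeta)$ form a probability on the subsets of $\zeta$. Gibbs' and Jensen's inequalities thus yield
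\begin{equation}\label{t3}
H(Y\mid\zeta)\le\log(CT)+\tfrac12H(\pi)+C\,\bbE\#Y .
\end{equation}

Given $\zeta$ and $Y$, we locate the first vertices of $\eta$ and $\gamma'$ by pointing out $o',v'$ in $Y$ and giving the two vectors above. This takes entropy at most $C(\bbE\#A+\mathsf e(\eta))$. Once $\eta$ is also known, $A$ is determined up to the at most $C\bar I$ vertices of $(\eta\setminus\zeta)\cup\{o',v'\}$. As in \eqref{entropy}, we get from \eqref{kraft} that
\[
2\log T+H(\eta,A)-\bbE|\eta|\log\mu\le\cH(\zeta)+H(Y\mid\zeta)+C\big(\bbE\#A+\mathsf e(\eta)\big).
\]
We insert \eqref{t1}, \eqref{t2} and \eqref{t3}. The terms $\log T$ cancel, and the lemma follows.
\end{proof}

\subsection{Conclusion}
Set $u:=e^{-2C_1-2}$. Let $G_n(A,v)$ be the weight of the walks from $0$ to $v$ that contain $A$ and have length between $1$ and $n$. Put
\[
\Xi_n:=\sum_{A,v}u^{\#A}G_n(A,v)^2 .
\]
Sample $(A,v)$ with probability $u^{\#A}G_n(A,v)^2/\Xi_n$. Given $(A,v)$, sample two independent walks $\eta,\eta'$ among those counted by $G_n(A,v)$, proportionally to $w$. We have
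\[
H(\eta\mid A,v)-\bbE|\eta|\log\mu=\bbE\log G_n(A,v)
\]
and
\[
H(A,v)=\log\Xi_n-\bbE\#A\,\log u-2\,\bbE\log G_n(A,v).
\]
Lemma \ref{transfer} therefore reads
\[
\tfrac12\log\Xi_n+\bbE\#A\le C_1\mathsf e(\eta).
\]

Given $(\eta,\eta')$, the set $A$ contains each common vertex with probability $u/(1+u)$. By conditional independence and Jensen's inequality,
\[
\mathsf e(\eta)^2\le\bbE\#(\eta\cap\eta')=(1+u^{-1})\,\bbE\#A .
\]
Hence $\frac12\log\Xi_n\le\sup_{a\ge0}(C\sqrt a-a)$, a bound that does not depend on $n$. Keeping only the terms with $A=\emptyset$ and letting $n\to\infty$, we get $B<\infty$. \qed

\section{Proof of Proposition \ref{infinite}}\label{sec:infinite}

This section involves no disorder. We assume that $B<\infty$ and look for a contradiction. Constants may now depend on $B$.

\subsection{Loop erasure}
The \emph{height} of a vertex is its first coordinate, and $X(\eta)$ is the change of height along $\eta$. Let $g_k(x)$ be the weight of the $k$-step walks from $0$ to $x$. Define
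\[
\gl(h):=\lim_{k\to\infty}\frac1k\log\sum_{\eta\in\cS_k}w(\eta)e^{hX(\eta)},\qquad
\chi(\gep,h):=\sum_{k\ge0}\sum_{\eta\in\cS_k}w(\eta)e^{-\gep k+hX(\eta)} .
\]
The function $\gl$ is convex and even, with $0\le\gl(h)\le|h|$. By submultiplicativity, the sum in its definition is at least $e^{k\gl(h)}$. So $\chi(\gep,h)\ge1/(\gep-\gl(h))$ for $\gep>\gl(h)$. For such $\gep$, let $P_{\gep,h}$ be the probability proportional to the terms of $\chi(\gep,h)$.

We recall a classical operation, see \cite[Section 1.5]{MS}. Let $\eta'$ start where $\eta$ ends. Follow $\eta$ until it first hits $\eta'$, and then follow $\eta'$. This gives a walk with the same two outer endpoints, and with a marked vertex among its first $|\eta|+1$ vertices. Given the result, the erased parts have weight at most $B$.

Let $\kappa(\gep,h)$ be the probability that independent walks with laws $P_{\gep,h}$ and $P_{\gep,-h}$ meet only at $0$. Then $\chi-\partial_\gep\chi=\kappa\chi^2$, and loop erasure shows that $\kappa\ge1/B$. Integrating, we obtain
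\begin{equation}\label{chi}
\frac1{\chi(\gep,h)}=\int_{\gl(h)}^\gep e^{\gep'-\gep}\kappa(\gep',h)\,d\gep' .
\end{equation}

The numbers $t_k:=e^{-k\gl(h)}\sum_{\eta\in\cS_k}w(\eta)e^{hX(\eta)}$ are submultiplicative. By \eqref{chi} with $\gep=\gl(h)+1/k$, they satisfy $\sum_{j\le k}t_j\le Ck$. So there is $j\le k$ with $t_j\le C$ and $t_{k-j}\le C$, and therefore
\begin{equation}\label{tilt}
\sum_{\eta\in\cS_k}w(\eta)e^{hX(\eta)}\le Ce^{k\gl(h)}\qquad\text{for all $k$ and $h$}.
\end{equation}
In particular $\gl(h)>0$ for $h\ne0$. Otherwise \eqref{tilt} would give $\sum_{x\in\Lambda_R}g_k(x)\ge1/2$ for some $R$ and all $k$, contradicting $G<\infty$.

For $m\ge1$, define the length $\xi(m)>0$ by $\gl(1/\xi(m))=1/m$. Put
\[
G_m:=\sum_{m/8\le k<2m}g_k,\qquad b(m):=\|G_m\|_2^2 .
\]
By \eqref{tilt}, half of the mass of $G_m$ lies in a cube of side $C\xi(m)$. Hence
\begin{equation}\label{bm}
b(m)\ge\frac{cm^2}{\xi(m)^4},\qquad\text{while}\qquad\sum_{m\text{ dyadic}}b(m)\le4B .
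\end{equation}
It is therefore enough to prove that $\xi(n)\le C\sqrt n$ for dyadic $n$.

\subsection{Regularity of the length scale}
The first lemma rests on the existence of the infinite self-avoiding walk. In high dimensions that was proved by Lawler \cite{Law}, with the lace expansion.

\begin{lemma}\label{kappa}
As $\gep\to0$, $\kappa(\gep,h)$ converges to a constant, uniformly over $h$ with $\gl(h)<\gep$.
\end{lemma}

\begin{proof}
We have $P_{\gep,h}(\gamma_s=y)\le g_s(y)e^{hy_1}$. So the probability that the two walks meet at times $s,s'$ with $s+s'>\ell$ is at most
\begin{equation}\label{late}
\sum_{s+s'>\ell}\sum_yg_s(y)g_{s'}(y),
\end{equation}
which tends to $0$ as $\ell\to\infty$. It thus suffices to show that $P_{\gep,h}$ has a unique local limit point as $\gep\to0$.

In this limit $h\to0$ and $\chi\to\infty$. Late visits to a fixed vertex are uniformly unlikely, since $G<\infty$. So every limit point $\nu$ is a law on infinite walks that satisfies, for each finite walk $\eta$,
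\begin{equation}\label{conf}
\nu(\eta\oplus d\gamma)=w(\eta)\,\nu(d\gamma)\,\ind_{\{\eta\oplus\gamma\text{ is self-avoiding}\}},
\end{equation}
where $\oplus$ denotes concatenation. The positive and negative parts of a difference of two solutions of \eqref{conf} are again solutions. It is therefore enough to exclude two mutually singular solutions $\nu,\nu'$ of mass one.

Let $a(\eta)$ be the $\nu$-probability that $\eta\oplus\gamma$ is self-avoiding, and define $a'$ from $\nu'$ in the same way. The $\nu$-probability of starting with $\eta$ is $w(\eta)a(\eta)$. Singularity thus implies
\begin{equation}\label{sing}
\sum_{\eta\in\cS_k}w(\eta)a(\eta)a'(\eta)\to0\qquad\text{as }k\to\infty .
\end{equation}

Take independent walks $\gamma\sim\nu$ and $\gamma'\sim\nu'$ starting at $0$, and a walk ending at $0$ whose reversal has law $P_{\gep,0}$. By \eqref{late}, there is $\ell$ such that, with probability at least $1/2$, all their mutual intersections occur within $\ell$ steps of $0$ along each walk. On this event, stop the third walk when it first hits $\gamma\cup\gamma'$, and call the result $\eta$. Moving inside $\gamma[0,\ell]\cup\gamma'[0,\ell]$, we can extend $\eta$ to a walk that ends with $\gamma[\ell,\infty)$. We can also extend it to one that ends with $\gamma'[\ell,\infty)$.

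These operations replace pieces of at most $2\ell$ steps, so by \eqref{conf} they have a bounded cost. Hence
\[
\sum_{k\ge0}e^{-\gep k}\sum_{\eta\in\cS_k}w(\eta)a(\eta)a'(\eta)\ge c_\ell\,\chi(\gep,0)\ge c_\ell/\gep
\]
for all small $\gep$. This contradicts \eqref{sing}.
\end{proof}

By Lemma \ref{kappa} and \eqref{chi}, as $\gep\to0$,
\begin{equation}\label{laplace}
E_{\gep,0}\big[\cosh(hX)\big]=(1+o(1))\frac\gep{\gep-\gl(h)}\qquad\text{uniformly for }\gl(h)<\gep .
\end{equation}

\begin{lemma}\label{regvar}
For every $u>0$, $\gl(uh)/\gl(h)\to u^2$ as $h\to0$.
\end{lemma}

\begin{proof}
Call a dyadic $h$ \emph{good} if $\gl(2^jh)\le8^j\gl(h)$ for all $j\ge1$. By \eqref{bm}, $\gl(h)\ge ch^2$ for small $h$. So there are arbitrarily small good values.

Along any sequence of good values tending to $0$, a subsequence of the convex functions $u\mapsto\gl(uh)/\gl(h)$ converges locally uniformly. The limit $\bar\gl$ satisfies $\bar\gl(1)=1$ and $\bar\gl(u)\le8u^3$ for $u\ge1$. Let $U\ge\max(u,1)$ and $a>\bar\gl(U)$. With $\gep=a\gl(h)$, \eqref{laplace} gives
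\[
a\big(E_{\gep,0}[\cosh(uhX)]-1\big)\to\frac{a\bar\gl(u)}{a-\bar\gl(u)} .
\]
The left side is a power series in $u^2$ with nonnegative coefficients. Its terms of degree at least $4$ in $u$ add up to at most $(u/U)^4$ times its value at $U$. Letting $a\to\infty$ and then $U\to\infty$, we see that $\bar\gl(u)$ is proportional to $u^2$. So $\bar\gl(u)=u^2$.

In particular $\gl(h)\le8\gl(h/2)$ for every small good $h$, and then $h/2$ is good too. So all small dyadic values are good, and the lemma follows.
\end{proof}

We draw two consequences. By \eqref{laplace} and Lemma \ref{regvar}, the law of $X/\xi(m)$ under $P_{1/m,0}$ converges to the density $\frac12e^{-|x|}$. Hence, for $\delta>0$ and $m\ge m_\delta$,
\begin{equation}\label{small}
\text{the walks from $0$ with $|\eta|\le2m$ and $|X|\le\delta\xi(m)$ have weight at most $C\delta m$.}
\end{equation}

Lemma \ref{regvar} also gives $\xi(j)\le C(j/k)^{1/3}\xi(k)$ for $j\le k$. By \eqref{tilt}, the change of height over any $j$ consecutive steps of a uniform $k$-step walk has $L^4$ norm at most $C\xi(j)$. Dyadic chaining then bounds the $L^4$ norm of the maximal absolute height by $C\sum_i2^{i/4}\xi(2^{-i}k)\le C\xi(k)$. Together with the convergence above, this provides a constant $C_2$ such that, for large $m$,
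\begin{equation}\label{climb}
\begin{gathered}
\text{the walks from $0$ with $|\eta|\le C_2m$, $X\ge\xi(m)$, and all heights}\\
\text{at least $-C_2\xi(m)$, have weight at least $cm$.}
\end{gathered}
\end{equation}

\subsection{Walks in a half-space}
For a symmetric random walk, splitting at the minimum shows that the probability of staying positive is of order $n^{-1/2}$ \cite{SA}. We prove an approximate version of this factorization.

Fix a large dyadic $n$. All constants below are independent of it. A \emph{half-space walk} is one whose heights are all nonnegative. Let $V(j)$ be the sum of $w(\eta)e^{-|\eta|/n}$ over the half-space walks that start at a given vertex of height $\lfloor j\rfloor$. The function $V$ is nondecreasing and at most $Cn$.

Loop erasure preserves the half-space. So for $1\le m\le C n$ and any integer $j\ge0$,
\begin{equation}\label{le}
\sum_\eta w(\eta)V(j+X(\eta))\le C'mV(j),
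\end{equation}
where the sum is over the half-space walks of length at most $m$ that start at a given vertex of height $j$.

\begin{lemma}\label{harnack}
There is $q$ such that $V(uj)\le Cu^qV(j)$ for all $u\ge1$ and $j\ge1$. Moreover, let $\mathsf h(m)$ be the weight of the half-space walks from $0$ with length in $[m,2m)$. Then, for dyadic $m\le n$,
\begin{equation}\label{repulsion}
\mathsf h(m)V(\xi(m))\le CmV(0).
\end{equation}
\end{lemma}

\begin{proof}
A single step in \eqref{le} gives $V(j+1)\le CV(j)$. For large $j\le C_2\xi(n)$, choose $m$ with $C_2\xi(m)=j$. Then \eqref{climb} and \eqref{le} give $V(j+j/C_2)\le CV(j)$. For $j\ge C_2\xi(n)$, \eqref{climb} gives $V(j)\ge cn$. These three bounds prove the first claim.

Put $\Phi(m):=\mathsf h(m)V(\xi(m))/(mV(0))$. Call a vertex \emph{high} if its height is at least $\delta\xi(m)$. By \eqref{le} and the first claim, the half-space walks from $0$ of length at most $2m$ that end high have weight at most $C_\delta mV(0)/V(\xi(m))$.

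Cut each of the other walks counted by $\mathsf h(m)$ at a time in $[m/2,m)$, and average over this time. If the first part ends high, we use the preceding bound for it and \eqref{tilt} for the second part. Otherwise the second part has $|X|\le\delta\xi(m)$, and we use \eqref{small}. We get
\[
\Phi(m)\le C_\delta+C\delta\,\Phi(m/2)\qquad\text{for }m\ge m_\delta .
\]
Choose $\delta$ with $C\delta\le1/2$. Since $\Phi(m)\le C_m$ for each fixed $m$, this proves \eqref{repulsion}.
\end{proof}

Let $P^+$ be the law on half-space walks from $0$ that is proportional to $w(\eta)e^{-|\eta|/n}$.

\begin{lemma}\label{energy}
We have $\sum_yP^+(y\in\gamma)^2\le C$.
\end{lemma}

\begin{proof}
For dyadic $m$, let $\pi_m(y)$ be the probability of visiting $y$ at a time in $[m,2m)$. Clearly $\|\pi_m\|_1\le m$ and $\pi_m\le1$. We claim that, for $m\ge8$,
\begin{equation}\label{sup}
\|\pi_m\|_\infty\le Cb(m)/m .
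\end{equation}
Up to a bounded contribution from small times, the sum in the lemma is then at most $2\sum_{m\le m'}\|\pi_m\|_1\|\pi_{m'}\|_\infty\le C\sum_{m'}b(m')$. This is bounded by \eqref{bm}.

Suppose first that $m\le n$. The part of the walk after $y$ contributes at most $V(y_1)$. Cut the part before $y$ into four pieces, the first three of lengths in $[m/8,m/4)$. There are $(m/8)^3$ ways to do this. Let $G^+(z)$ be the weight of the half-space walks from $0$ to $z$ with length in $[m/8,m/4)$. Keeping the half-space constraint only on the first piece, we get
\[
\pi_m(y)\le\frac C{m^3V(0)}\sum_{z+x+x'+x''=y}G^+(z)G_m(x)G_m(x')G_m(x'')V(y_1).
\]
By symmetry we may assume that $|x_1|\ge\max(|x_1'|,|x_1''|)$. Lemma \ref{harnack} then gives
\[
V(y_1)\le C\big(1+|x_1|/\xi(m)\big)^q\,\big(V(z_1)+V(\xi(m))\big).
\]
The sum over $x',x''$ is at most $\|G_m*G_m\|_\infty\le b(m)$. The sum over $x$ is at most $Cm$, by \eqref{tilt}. The sum over $z$ is at most $CmV(0)$, by \eqref{le} and \eqref{repulsion}. This proves \eqref{sup} for $m\le n$.

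If $m>n$, give the first piece any length less than $n/4$, and use $V(y_1)\le Cn$. There are now at least $cnm^2$ ways to cut, and the first pieces have weight at most $CV(0)$. We obtain \eqref{sup} again.
\end{proof}

\subsection{Conclusion}
Take two independent walks with law $P^+$. Put in front of each the straight segment from $o:=-4Ke_1$ to $0$. Reverse the first one, and glue it to the second by Proposition \ref{glue}. By Lemma \ref{energy}, $\bbE I\le C$, so $I\le2C$ with probability at least $1/2$.

By (i) and (ii), the point $o$ is within distance $3K$ of any lowest vertex of the glued walk. Given that walk, there are thus boundedly many possibilities for $o$. Property (iii) yields
\[
V(0)^2\le C\chi(1/n,0)\le Cn .
\]

On the other hand, a walk with $X>0$ is at its running maximum at least $X$ times. If we cut it at such a time, the first part, reversed and reflected, is a half-space walk. Hence
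\[
V(0)\,\chi(1/n,0)\ge\chi(1/n,0)\,E_{1/n,0}[\max(X,0)]\ge c\,\xi(n)\,\chi(1/n,0).
\]
The last two displays give $\xi(n)\le C\sqrt n$ for all large dyadic $n$, which contradicts \eqref{bm}. This proves Proposition \ref{infinite}, and with it Theorem \ref{main}. \qed

\end{document}
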